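\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Eb}{\mathbf E}
\newcommand{\Pb}{\mathbf P}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\lT}{\mathfrak l}
\newcommand{\ngl}{\mathfrak n}
\newcommand{\Ap}{\mathscr A_+}
\newcommand{\Hs}{\mathscr H}
\newcommand{\F}{\mathcal F}
\newcommand{\W}{\mathcal W}
\newcommand{\M}{\mathcal M}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Sharp diffusivity and quenched invariance principle\\ in the curl of 2-d stochastic heat equations}
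\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent A Brownian particle is advected by the curl of a stationary solution to the 2-d stochastic heat equation with operator $-(-\Delta)^s$. For $s\ge1$, Feltes and Weber showed that its diffusivity $D(t)$ grows like $\sqrt{\log t}$, in the Tauberian sense and up to $\log\log$ factors. We prove that
$D(t)=\frac2{\sqrt\pi}\sqrt{\log t}-4\cdot\mathbf 1_{\{s=1\}}+o(1)$,
with an error of at most $(\log\log t)^C/\sqrt{\log t}$. The result covers the static curl of the Gaussian Free Field, for which the best known error was $(\log t)^{1/4+\varepsilon}$. We also prove an almost sure invariance principle for every $s\ge0$ and for all the logarithmically accelerated dynamics of Feltes and Weber, and we find the exact growth of $D(t)$ for the latter. The main tool is Gaussian concentration for the quenched transition kernel.
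\end{abstract}

\section{Introduction and main result}

We consider a particle in $\R^2$ carried by an incompressible flow which evolves at random,
\begin{equation}\label{sde}
\ud X_t=\omega_t(X_t)\ud t+\sqrt2\ud B_t,\qquad X_0=0 .
\end{equation}
Here $B$ is a standard Brownian motion and $(\omega_t(x))_{t\in\R,x\in\R^2}$ is an independent centred Gaussian field with
\begin{equation}\label{cov}
\Eb[\omega_r(x)\otimes\omega_t(y)]=\int e^{\iota p\cdot(x-y)-m(p)|t-r|}\,\frac{p^\perp\otimes p^\perp}{|p|^2}\,\varpi(\mathrm dp),\qquad
\varpi(\mathrm dp):=\hat V(p)\frac{\mathrm dp}{(2\pi)^2}.
\end{equation}
We write $\iota=\sqrt{-1}$ and $p^\perp=(p_2,-p_1)$. The mollifier $\hat V$ is a radial, non-negative Schwartz function with $\hat V(0)=1$. Each $\omega_t$ is the curl of a regularised Gaussian Free Field (GFF), and $m(p)$ is the rate at which the mode $p$ is refreshed. We treat both families of Feltes and Weber \cite{FW}:
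\begin{align}
m(p)&=|p|^{2s},&&s\in[0,\infty),\label{ms}\\
m(p)&=|p|^2\big(\log(e+|p|^{-2})\big)^\gamma,&&\gamma>0.\label{mg}
\end{align}
In the first, $\omega$ is the stationary solution to $\mathrm d\omega=-(-\Delta)^s\omega\ud t+\sqrt2\,\nabla^\perp(-\Delta)^{\frac{s-1}2}\mathrm dW$ with mollified noise, and $s=1$ is the stochastic heat equation (SHE). We add the static field $m=0$ to this family and label it $s=\infty$. Averaging over both $B$ and $\omega$, we set
\[
D(t):=\frac{\E|X_t|^2}t,\qquad \widetilde D(\lambda):=\int_0^\infty e^{-\lambda t}\,\E|X_t|^2\ud t .
\]

For the static field, the growth $D(t)\approx\sqrt{\log t}$ was predicted in \cite{FFQSS}. T\'oth and Valk\'o \cite{TV} proved superdiffusivity. Cannizzaro, Haunschmid-Sibitz and Toninelli \cite{CHT} obtained the predicted order for $\widetilde D$ up to $\log\log$ factors, and Chatzigeorgiou, Morfe, Otto and Wang \cite{CMOW} obtained it for $D$ up to constants. Armstrong, Bou-Rabee and Kuusi \cite{ABK} then proved a quenched invariance principle together with
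\begin{equation}\label{abk}
D(t)=\frac2{\sqrt\pi}\sqrt{\log t}+O\big((\log t)^{1/4+\varepsilon}\big).
\end{equation}
Their theory covers non-Gaussian fields and all dimensions, for drifts that do not depend on time. Exact leading constants are also known for the 2-d stochastic Burgers equation \cite{CMT} and exclusion process \cite{Mo}.

For the dynamic environments, the best result known to us is still the main theorem of \cite{FW}: if $s\ge1$, then $\lambda^2\widetilde D(\lambda)/\sqrt{|\log\lambda|}$ lies between constant multiples of $(\log|\log\lambda|)^{\mp(1+\varepsilon)}$. Our main result determines $D(t)$ itself up to a vanishing error.

\begin{theorem}\label{main}
Let $s\in[1,\infty]$. There is a constant $C$, depending on $s$ and $V$, such that for all large $t$
\[
\Big|\,D(t)-\frac2{\sqrt\pi}\sqrt{\log t}+4\cdot\mathbf 1_{\{s=1\}}\Big|\le\frac{(\log\log t)^C}{\sqrt{\log t}} .
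\]
\end{theorem}

In particular $\lambda^2\widetilde D(\lambda)=\frac2{\sqrt\pi}\sqrt{|\log\lambda|}-4\cdot\mathbf 1_{\{s=1\}}+o(1)$. So the dynamics of the SHE does slow the particle down, by an amount that does not depend on the mollifier. For $s=\infty$ the theorem improves \eqref{abk}.

Next we identify the scaling limit. Let $P^\omega$, with expectation $E^\omega$, be the law of $X$ given the whole space-time field $\omega$.

\begin{theorem}\label{qip}
Let $s\in[0,\infty]$ in \eqref{ms} or $\gamma>0$ in \eqref{mg}. For almost every $\omega$, as $T\to\infty$, the law under $P^\omega$ of
\[
X^T(t):=\sqrt{\frac2{T\,D(T)}}\;X_{tT},\qquad t\ge0,
\]
converges weakly on $C([0,\infty);\R^2)$ to that of a standard Brownian motion, and $E^\omega|X_T|^2/\E|X_T|^2\to1$. If $s<1$ or $\gamma>1$, then $D(T)$ converges to a finite positive limit.
\end{theorem}

For $s=\infty$ this is due to \cite{ABK}, and we give a different proof. For $s<1$, an invariance principle in probability with respect to $\omega_0$ was deduced in \cite{FW} from \cite{KO}.

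For the dynamics \eqref{mg}, the order of $\widetilde D$ was found in \cite{FW} when $\gamma\ge\frac12$. We give the exact asymptotics in the whole superdiffusive range.

\begin{theorem}\label{logs}
For the environment \eqref{mg}, as $t\to\infty$,
\[
D(t)\sim\begin{cases}
\frac2{\sqrt\pi}\sqrt{\log t}&\text{if }0<\gamma<\frac12,\\[2pt]
2\big(\sqrt{1+1/\pi}-1\big)\sqrt{\log t}&\text{if }\gamma=\frac12,\\[2pt]
\frac1{2\pi(1-\gamma)}(\log t)^{1-\gamma}&\text{if }\frac12<\gamma<1,\\[2pt]
\frac1{2\pi}\log\log t&\text{if }\gamma=1 .
\end{cases}
\]
\end{theorem}

Theorems \ref{main} and \ref{logs} agree with the flow
\[
\frac{\mathrm d\nu}{\mathrm d\log t}=\frac1{8\pi(\nu+\mu)},\qquad \nu=\frac{D(t)}4,\quad\mu=t\,m(t^{-1/2}).
\]
Its static version underlies \cite{FFQSS,CMOW,ABK}. We reach it by a route which needs neither an infrared cut-off nor coarse-grained coefficients. Since $\omega_t$ is a smoothed and projected white noise, its Cameron--Martin directions are bounded in $L^2$. By Girsanov's formula, the variance of a quenched expectation is then controlled by the time integral of the supremum of the heat kernel. Nash's bound $C/t$ contributes a constant on each dyadic time scale, which just fails to give concentration. We improve it by treating the kernel, on cells of side about $\sqrt t$, as a random matrix. The resulting concentration is strong enough to linearise $E^\omega X_t$ in $\omega$, and the flow is read off from the linear term. The use of Poincar\'e inequalities in the environment is familiar from stochastic homogenisation, see e.g.\ \cite{GO}.

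\begin{remark}
Our argument is written for Gaussian fields in two dimensions, and so does not reach the generality of \cite{ABK} in the static case. We do not identify the third term in the expansion of $D(t)$.
\end{remark}

\subsection{Structure of the paper}
Section \ref{s:set} fixes the notation. Section \ref{s:fock} derives a weak lower bound on the spreading of the particle, and Section \ref{s:heat} turns it into a quenched heat kernel bound. Theorem \ref{qip} is proved in Section \ref{s:qip}. Section \ref{s:lin} contains a quenched local limit theorem and the linearisation. Theorems \ref{main} and \ref{logs} follow in Section \ref{s:end}. Three estimates of a standard kind are proved in Appendix \ref{s:app}.

\section{Setting and preliminaries}\label{s:set}

We write $\Pb$ for the law of $\omega$ and $\P$ for the annealed law. The norm of $L^q(\P)$ is $\|\cdot\|_q$, and that of $L^q(\R^2)$ is $|\cdot|_q$. The $\sigma$-field $\F_t$ is generated by all of $\omega$ and by $(B_r)_{r\le t}$. Constants $c,C$ may change from line to line.

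\subsection{The environment seen from the particle}
Almost surely $\omega$ is locally H\"older in time, smooth in space and of logarithmic growth. Let $\rho_{r,t}(x,y)$ be the quenched transition density, $P_{r,t}$ the operator with this kernel, and $\rho_t:=\rho_{0,t}(0,\cdot)$. Since $\omega$ is divergence-free, the kernel is doubly stochastic, and Nash's argument \cite{Na} and the energy inequality give
\begin{equation}\label{nash}
\rho_{r,t}(x,y)\le\frac C{t-r},\qquad 2\int_r^t|\nabla P_{r',t}f|_2^2\ud r'\le|f|_2^2 .
\end{equation}
The same holds for the adjoint evolution $P^*_{r,t}$ and for the diffusion killed outside a square. It\^o's formula gives
\begin{equation}\label{ito}
2\int_r^t\!\int\rho_{r'}|\nabla P_{r',t}f|^2\ud r'\le E^\omega|f(X_t)|^2 .
\end{equation}

The reversed field $\check\omega_t:=-\omega_{-t}$ has law $\Pb$, and its kernel from $(-t,y)$ to $(-r,x)$ is $\rho_{r,t}(x,y)$. By translation invariance, it follows that $\eta_t:=\omega_{t+\cdot}(X_t+\cdot)$ has law $\Pb$ under $\P$. Moreover, given $\eta_t$, the paths $X_{t+\cdot}-X_t$ and $X_{t-\cdot}-X_t$ are independent, with laws $P^{\eta_t}$ and $P^{\check\eta_t}$. Put
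\begin{gather*}
\sigma(t)^2:=\E|X_t|^2=:4t\,\nu(t),\qquad X^*_t:=\sup_{r\le t}|X_r|,\qquad\phi_t:=E^\omega X_t,\\
U_k(t):=E^\omega e^{\iota k\cdot X_t},\qquad\Phi_k(t):=\Eb U_k(t),\qquad v_k(t):=\|U_k(t)-\Phi_k(t)\|_2 .
\end{gather*}
The annealed law is rotation invariant, so $\Eb\phi_t=0$ and $\Phi_k$ is real. Conditioning on $\eta_t$ gives
\begin{gather}
\sigma(t+r)^2=\sigma(t)^2+\sigma(r)^2-2\Eb[\phi_t(\check\omega)\cdot\phi_r(\omega)],\label{add}\\
|\Phi_k(2t)-\Phi_k(t)^2|\le v_k(t)^2,\qquad|\Phi_k(2t)|\le\Eb|U_k(t)|^2.\label{mult}
\end{gather}
By \eqref{nash} and Lemma \ref{roughlem}, for $t>0$ and $q\ge2$,
\begin{equation}\label{rough}
c\le\nu(t)\le C\log(2+t),\qquad\|X_t^*\|_q\le Cq\sqrt{t\log(2+t)} .
\end{equation}

\subsection{Derivatives in the environment}
The letter $h$ always denotes an element of the unit ball of the Cameron--Martin space of $\omega$. It is smooth in space and divergence-free. Any linear functional of $h$ is bounded by the standard deviation of the same functional of $\omega$. Hence, by \eqref{cov} and duality, for every $t$ and every interval $I$,
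\begin{equation}\label{cm}
|h_t|_2+|h_t|_\infty\le C,\qquad\int_I\int\big(|I|^{-1}+m(p)\big)|\hat h_r(p)|^2\ud p\ud r\le C .
\end{equation}
Let $\partial_h$ be the derivative in the direction $h$, and $|\partial Y|:=\sup_h|\partial_hY|$. We use the Gaussian Poincar\'e inequality \cite{Pi,Bo}
\begin{equation}\label{poinc}
\|Y-\Eb Y\|_q\le C\sqrt q\,\big\||\partial Y|\big\|_q,\qquad q\ge2,
\end{equation}
and the fact that the projection of $Y$ on the first chaos has $L^2$ norm $\sup_h|\Eb\,\partial_hY|$. If $F$ is a function of the path up to time $T$, of at most linear growth, Girsanov's formula gives
\begin{equation}\label{gir}
\partial_hE^\omega F=E^\omega[F\M^h_{0,T}],\qquad\M^h_{r,t}:=\frac1{\sqrt2}\int_r^th_{r'}(X_{r'})\cdot\mathrm dB_{r'} .
\end{equation}
As $h$ is bounded, $|\partial E^\omega F|$ has all moments and \eqref{poinc} applies. For $F=f(X_T)$, It\^o's formula shows that
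\begin{equation}\label{duh}
E^\omega[f(X_T)\M^h_{t,T}]=\int_t^T\!\int\rho_r\,h_r\cdot\nabla P_{r,T}f\ud r .
\end{equation}
The central quantity of the paper is
\begin{equation}\label{Theta}
\Theta(t):=\sup_h\int_t^{2t}\!\int\rho_r|h_r|^2\ud r\le Ct|\rho_t|_\infty\le C .
\end{equation}
Together with $|h_r|_\infty\le C$, this bound gives $E^\omega(\M^h_{0,T})^2\le C\log T$ for $T\ge2$.

\subsection{Conventions}
From now on $T$ is large and $\lT:=\log\log T$. The \emph{windows} are the intervals $\W_a:=[Te^{-\lT^a},T]$, $a\ge2$.

For a random variable $Y$ and a number $Z>0$, both depending on $T$, we write $Y\prec Z$ if for every $a$ there is $C$ such that $\|Y\|_{\lT^a}\le\lT^CZ$ for large $T$, uniformly in any further parameters. This relation is stable under products, and under maxima over $e^{\lT^b}$ variables for fixed $b$. It implies that for every $a$ there is $C$ with $\P(|Y|>\lT^CZ)\le e^{-\lT^a}$. By H\"older's inequality the converse holds if $Y\prec(\log T)^AZ$ for some $A$. We call $Y$ \emph{negligible} if $Y\prec(\log T)^{-A}$ for all $A$, and denote such terms by $\ngl$.

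To prove an estimate of this kind we fix $a\ge2$ and set
\begin{equation}\label{t0}
q:=\lT^a,\qquad n:=\lceil\lT^{a+2}\rceil,\qquad t_0:=2^{-n}T .
\end{equation}
For quantities that depend on $t_0$, the symbols $\prec$ and $\ngl$ refer to moments of order $O(q)$. The purpose of \eqref{t0} is that $(t_0/T)^{c/q}$ is negligible, while only $n$ dyadic scales separate $t_0$ from $T$.

A \emph{rate} is a deterministic function $\theta=\theta(T)$ with three properties: $\theta\ge(\log T)^{-A}$ for some $A$; $\lT^j\theta\to0$ for every $j$; and $\theta(t)\asymp\theta(T)$ on each window. An estimate at time $T$ in terms of $\lT$ and a rate thus also applies at all times in a window.

\section{Operators on Fock space}\label{s:fock}

This section runs a crude version of the recursion of \cite{Yau,CHT,FW}, at non-zero external momentum. The depth is fixed, so constants may depend on the degree of the chaos, which in this section we call $n$.

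Identify the $L^2$ space of $\omega_0$ with $\bigoplus_nH_n$, where $H_n=L^2_{\rm sym}(\varpi^{\otimes n})$. For $k\in\R^2$, the semigroup $F\mapsto\E[e^{\iota k\cdot X_t}F(\omega_t(X_t+\cdot))\,|\,\omega_0]$ has generator $\mathcal L_k=-S+\Ap-\Ap^*$. Writing $K$ for the sum of $k$ and all the momenta, $S$ is multiplication by $|K|^2+\sum_im(p_i)$ and
\[
\Ap f(p_{1:n+1})=\frac1{\sqrt{n+1}}\sum_{i=1}^{n+1}\frac{p_i\times K}{|p_i|}f(p_{1:n+1\setminus i}).
\]
For $k=0$ this is \cite[Section 3]{FW} with another normalisation. For general $k$ one replaces $\nabla$ by $\nabla+\iota k$. Let $\Hs_1:=0$ and $\Hs_{j+1}:=\Ap^*(\lambda+S+\Hs_j)^{-1}\Ap$. The truncation bounds of \cite{LQSY}, see also \cite[Section 4]{FW}, are
\begin{equation}\label{lqsy}
\lb f,(\lambda+S+\Hs_{2j})^{-1}f\rb\le\lb f,(\lambda-\mathcal L_k)^{-1}f\rb\le\lb f,(\lambda+S+\Hs_{2j-1})^{-1}f\rb .
\end{equation}
They rest only on the tridiagonal form of the generator, and hold for $f\in H_0$, or for $k=0$ and $f\in H_1$. If $w\ge0$ is a multiplier on $H_{n+1}$, then Cauchy--Schwarz and $\zeta\times K=\zeta\times(K+\zeta)$ give, on $H_n$,
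\begin{equation}\label{cs}
\Ap^*w\Ap\le(n+1)\int\min\{|K|,|K+\zeta|\}^2\,w(p_{1:n},\zeta)\,\varpi(\mathrm d\zeta).
\end{equation}

\begin{lemma}\label{fock}
Let $s\in[1,\infty]$, $\Lambda(x):=\log(e+\log_+\frac1x)$ and $\kappa(p_{1:n}):=\max\{\sqrt\lambda,|k|,|p_1|,\dots,|p_n|\}$. For all $j,n\ge0$ there is $c>0$, independent of $\lambda$ and $k$, such that $S+\Hs_{2j+1}\ge c|K|^2\Lambda(\kappa)^j$ on $H_n$.
\end{lemma}

\begin{proof}
The case $j=0$ is clear. Assume the claim for $j-1$ and all $n$. Let $\mathcal E$ be the set of $(n+1)$-tuples in which one momentum $\xi$ satisfies $2(n+1)\kappa(p_{1:n})\le|\xi|\le1$, where $p_{1:n}$ are the others. On $\mathcal E$ we have $|\xi|/2\le|K|\le3|\xi|/2$ and $\lambda+S\le C|\xi|^2$. Use the induction hypothesis on $H_{n+2}$ in \eqref{cs}, and split the integral at $|\zeta|=3|\xi|$. This shows that, as a form on functions supported in $\mathcal E$,
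\[
\lambda+S+\Hs_{2j}\le C|\xi|^2\Big(1+\int_{|\xi|}^1\frac{\mathrm dx}{x\Lambda(x)^{j-1}}\Big)\le W(\xi):=C|\xi|^2\frac{\log(e/|\xi|)}{\Lambda(|\xi|)^{j-1}} .
\]
Given $f\in H_n$, let $g:=(n+1)^{-1/2}W(\xi)^{-1}|\xi|^{-1}(\xi\times K)f(p_{1:n})$ on $\mathcal E$, and $g:=0$ elsewhere. Then
\[
\lb f,\Hs_{2j+1}f\rb\ge2\operatorname{Re}\lb g,\Ap f\rb-\lb g,Wg\rb\ge\mathrm{Diag}-2|\mathrm{Off}|,
\]
where $\mathrm{Diag}=\lb g,Wg\rb$ and Off collects the terms of $\lb g,\Ap f\rb$ in which the created momentum is not $\xi$. Integrating over $\xi$ gives $\mathrm{Diag}\ge\lb f,|K|^2(c\Lambda(\kappa)^j-C)f\rb$. With $F:=|K||f|$ and $W\ge c|\xi|^2$,
\[
|\mathrm{Off}|\le C\int\frac{\mathbf 1_{\{|p_n|\le|\xi|\}}}{|\xi|^2}F(p_{1:n})F(p_{1:n-1},\xi)\ud\varpi^{\otimes(n+1)}\le C\lb F,F\rb,
\]
by Schur's test with the weight $|p|^{-1}$. Hence $\Hs_{2j+1}\ge|K|^2(c\Lambda(\kappa)^j-C)$. Since $\Hs_{2j+1}\ge0$, we conclude by adding a small multiple of this inequality to $S\ge|K|^2$.
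\end{proof}

We say that the particle \emph{spreads at level $\nu_*$ at time $t$} if $\P(|X_\tau|^2\le\nu_*t)\le\frac1{100}$ for some $\tau\le t$.

\begin{corollary}\label{spread}
Let $s\in[1,\infty]$ and $j\ge1$. At all large times $T$ the particle spreads at level $\lT^j$.
\end{corollary}

\begin{proof}
Take $\lambda=1/T$ and $f=1$ in \eqref{lqsy}. By Lemma \ref{fock}, for $|k|^2\le\lambda$,
\[
\int_0^\infty\lambda e^{-\lambda\tau}\Phi_k(\tau)\ud\tau\le\big(1+cT|k|^2\lT^{j+1}\big)^{-1}.
\]
For other $k$ the left side is at most $1$. Averaging over a Gaussian $k$ with covariance $(T\lT^j)^{-1}\mathrm{Id}$, we find that $\int\lambda e^{-\lambda\tau}\E\exp(-|X_\tau|^2/(2T\lT^j))\ud\tau\to0$. So the expectation is small for some $\tau\le T$.
\end{proof}

For the family \eqref{mg} we only need $j=1$ in \eqref{lqsy}, as in \cite[Section 7]{FW}. Let $k=0$ and $\mathcal V:=\omega^1_0(0)\in H_1$, so that $|\mathcal V(p)|^2=p_2^2/|p|^2$. By \cite[Section 2]{FW}, $\lambda^2\widetilde D(\lambda)=4+4\lb\mathcal V,(\lambda-\mathcal L_0)^{-1}\mathcal V\rb$. Splitting \eqref{cs} at $|\zeta|=|p|$ gives $\Hs_2\le C|p|^2J(p)$ on $H_1$, where $J(p):=1+\int_{|\zeta|>|p|}\varpi(\mathrm d\zeta)/m(\zeta)$. Therefore
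\begin{equation}\label{two}
\int\frac{2\varpi(\mathrm dp)}{\lambda+m(p)+C|p|^2J(p)}\le\lambda^2\widetilde D(\lambda)-4\le\int\frac{2\varpi(\mathrm dp)}{\lambda+m(p)} .
\end{equation}
As $p\to0$, $J(p)$ is of order $|\log|p||^{1-\gamma}$ if $\gamma<1$, and of order $\log|\log|p||$ if $\gamma=1$.

\section{A quenched heat kernel bound}\label{s:heat}

The next result converts annealed spreading into a gain over Nash's bound. It holds for every $m$.

\begin{proposition}\label{heat}
Let $\theta$ be a rate, and suppose that the particle spreads at level $1/\theta(t)$ at all large times $t$. Then $|\rho_T|_\infty\prec\theta/T$, and so $\Theta(T)\prec\theta$.
\end{proposition}

\begin{proof}
Fix $a\ge2$. Let $M:=\lT^{a+2}$, and let $Q$ be the centred square of side $\sqrt T\exp(\lT^{a+1})$. By \eqref{nash} it suffices to show that $|\rho_T|_\infty\le CM\theta/T$ outside an event of probability $e^{-\lT^a}$.

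\emph{Step 1: a random matrix.} Let $t\in\W_2$. Tile $Q$ by $N\le\exp(3\lT^{a+1})$ squares of side $d\in[\sqrt t/200,\sqrt t/100]$. Let $e_\alpha$ be their $L^2$-normalised indicators, and $\Pi$ the orthogonal projection onto their span. By hypothesis there is $\tau\le t/M$ such that
\begin{equation}\label{tau}
\P(|X_\tau|\le\varrho)\le\tfrac1{100},\qquad\text{where }\varrho^2\asymp t/(M\theta).
\end{equation}
Consider the $N\times N$ matrix $\mathsf A_r:=\Pi P_{r,r+\tau}\Pi$. For a unit vector $f$ in the range of $\Pi$, \eqref{duh} gives
\[
\partial_h\lb e_\alpha,\mathsf A_rf\rb=\int_r^{r+\tau}\lb P^*_{r,r'}e_\alpha,\,h_{r'}\cdot\nabla P_{r',r+\tau}f\rb\ud r' .
\]
By Jensen's inequality, $\sum_\alpha(P^*_{r,r'}e_\alpha)^2\le P^*_{r,r'}\sum_\alpha e_\alpha^2\le d^{-2}$. So \eqref{cm} and \eqref{nash} yield the deterministic bound
\[
\sum_\alpha|\partial\lb e_\alpha,\mathsf A_rf\rb|^2\le C\tau\int_r^{r+\tau}\!\int\sum_\alpha(P^*_{r,r'}e_\alpha)^2|\nabla P_{r',r+\tau}f|^2\ud r'\le\frac{C\tau}{d^2}\le\frac CM .
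\]
Time reversal gives the same bound for $\mathsf A_r^*$. By Lemma \ref{matrix} and Jensen's inequality,
\[
Z_t:=\frac1t\int_t^{2t}\|\mathsf A_r-\Eb\mathsf A_r\|_{\rm op}\ud r\qquad\text{satisfies}\qquad\Pb(Z_t>\tfrac1{100})\le2Ne^{-cM}\le e^{-cM/2}.
\]

\emph{Step 2: decay in $L^2$.} Let $\rho^Q$ be the kernel killed outside $Q$, and $w_r:=\rho^Q_{0,r}(x,\cdot)$ for an arbitrary $x\in Q$. The norm $|w_r|_2$ decreases in $r$, and $0\le w_{r+\tau}\le P^*_{r,r+\tau}w_r$. The Poincar\'e inequality on the cells gives $|w-\Pi w|_2\le d|\nabla w|_2$. Hence, for $r\in[t,2t]$,
\[
|w_{3t}|_2\le d|\nabla w_{r+\tau}|_2+d|\nabla w_r|_2+\|\mathsf A_r-\Eb\mathsf A_r\|_{\rm op}|w_t|_2+\big|(\Eb P^*_{r,r+\tau})\Pi w_r\big|_2 .
\]
The operator $\Eb P^*_{r,r+\tau}$ has Fourier multiplier $\Phi_k(\tau)$. By isotropy this is $\E J_0(|k||X_\tau|)$, where the Bessel function $J_0$ is bounded by $1$ and vanishes at infinity. So \eqref{tau} gives $|\Phi_k(\tau)|\le\frac1{50}$ for $|k|\ge C/\varrho$. As $|\Pi w_r|_1\le1$, the last term above is at most $\frac1{50}|w_t|_2+C/\varrho$.

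Now average over $r$. By the energy inequality, each gradient term contributes at most $\frac1{100}|w_t|_2$. On the event $\{Z_t\le\frac1{100}\}$ we obtain
\[
\sqrt{3t}\,|w_{3t}|_2\le\tfrac1{10}\sqrt t\,|w_t|_2+C\sqrt{M\theta}.
\]
We iterate this over $t=3^{-j}T$, $2\le j\le\lT^{3/2}$, starting from \eqref{nash}. Outside an event of probability $e^{-cM/3}$, it follows that $|\rho^Q_{0,T/3}(x,\cdot)|_2^2\le CM\theta/T$ for all $x\in Q$.

\emph{Step 3: conclusion.} The same bound holds for $\rho^Q_{T/3,2T/3}(\cdot,y)$ by time reversal. By Cauchy--Schwarz, $\rho^Q_{0,2T/3}\le CM\theta/T$. On $[2T/3,T]$ we use double stochasticity for the surviving mass and \eqref{nash} for the rest:
\[
|\rho_T|_\infty\le\frac{CM\theta}T+\frac CTP^\omega(X\text{ leaves }Q\text{ before }T).
\]
By \eqref{rough} and Markov's inequality, the exit probability is at most $\theta$ outside an event of probability $\exp(-\lT^{a+1})$.
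\end{proof}

\begin{corollary}\label{rate}
For every environment in Theorem \ref{qip} there is a rate $\theta$ with $\Theta(T)\prec\theta$. One can take $\theta=(\log T)^{-2}$ if $s<1$, and $\theta=(\log T)^{-\gamma}$ for \eqref{mg}.
\end{corollary}

\begin{proof}
Let $s\ge1$. By Corollary \ref{spread} and a diagonal argument, the particle spreads at all large times $t$ at a level $\nu_0(t)\ge1$ which outgrows every power of $\log\log t$. The formula $1/\theta(T):=\frac12\inf_t\nu_0(t)(1+\log T/\log t)$, with the infimum over these times, defines a rate with $1/\theta\le\nu_0$. So Proposition \ref{heat} applies.

In the other cases let $\mu:=T\,m(T^{-1/2})$, which is $T^{1-s}$ or $(\log(e+T))^\gamma$. Split $h=h^<+h^>$ at frequency $T^{-1/2}$. Above this frequency $m(p)\ge c\mu/T$, so \eqref{nash} and \eqref{cm} give $\int_T^{2T}\!\int\rho_r|h_r^>|^2\ud r\le C/\mu$. Below it $m(p)\ge\mu|p|^2$, so by Cauchy--Schwarz and \eqref{cm}
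\[
\int_T^{2T}|h_r^<|_\infty^2\ud r\le C\int_{|p|^2\le1/T}\frac{\mathrm dp}{T^{-1}+\mu|p|^2}=\frac{C\pi\log(1+\mu)}\mu .\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{qip}}\label{s:qip}

Let $\theta$ be any rate with $\Theta(T)\prec\theta$. Below, $F$ is a function on $C([0,T];\R^2)$ which is $1$-Lipschitz for the supremum norm and vanishes at the zero path. We have no gain in \eqref{Theta} at short times, so we first show that they do not matter.

\begin{lemma}\label{layer}
With $t_0$ as in \eqref{t0}, $\sup_h|E^\omega[F\M^h_{0,t_0}]|=\ngl\sqrt T$.
\end{lemma}

\begin{proof}
We may take $F$ real. Let $G(\omega):=E^\omega F$ and $Y:=\E[F|\F_{t_0}]-G(\omega)$. The quantity in question is at most $C\sqrt{\log T}\,(E^\omega Y^2)^{1/2}$, so we must show that $\|Y\|_q=\ngl\sqrt T$.

Let $F':=F(X_{t_0+\cdot}-X_{t_0})$. Cover $[0,T+t_0]$ by intervals of length $t_0$ and use \eqref{rough} with fourth moments to get $\|F-F'\|_2\le C(t_0/T)^{1/4}\sqrt{T\log T}$. Now $\E[F'|\F_{t_0}]=G(\eta_{t_0})$ has the same law as $G(\omega)$. Hence
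\[
\|G(\eta_{t_0})-G(\omega)\|_2^2=2\E[G(\omega)(F-F')]\le C(t_0/T)^{1/4}\,T\log T .
\]
Thus $\|Y\|_2\le C(t_0/T)^{1/8}\sqrt{T\log T}$, while $\|Y\|_{2q}\le Cq\sqrt{T\log T}$. Interpolation gives the claim.
\end{proof}

\begin{proposition}\label{conc}
For every $a$ there is $C$ such that, for large $T$ and $2\le b\le\lT^a$,
\[
\|E^\omega F-\E F\|_b\le\lT^C\sqrt\theta\,\big(\|F\|_b+\sqrt T\big).
\]
\end{proposition}

\begin{proof}
By \eqref{gir}, Lemma \ref{layer} and Cauchy--Schwarz,
\[
|\partial E^\omega F|\le(E^\omega|F|^2)^{1/2}\Big(\sum_{0\le j<n}\Theta(2^jt_0)\Big)^{1/2}+\ngl\sqrt T .
\]
The sum is at most $\lT^C\theta$ outside an event of probability $\exp(-\lT^{a+2})$. By \eqref{rough} and \eqref{Theta}, that event contributes $\ngl\sqrt T$ to the $L^b$ norm. Now apply \eqref{poinc}.
\end{proof}

Taking $F=(e^{\iota k\cdot X_T}-1)/|k|$ and $b=2$, we see that the hypothesis of the next lemma holds with $\epsilon=\sqrt\theta$.

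\begin{lemma}\label{clt}
Let $\epsilon$ be a rate such that $v_k(T)\le\lT^C\epsilon|k|\sigma(T)$ for all $k$ and large $T$. Then, with $\nu=\nu(T)$ and a new constant $C$,
\[
\Big|\frac{\nu(t)}\nu-1\Big|\le\lT^C\epsilon^2\ \text{ on each window},\qquad|\Phi_k(T)-e^{-\nu|k|^2T}|\le\lT^C\epsilon^2\nu|k|^2T\ \text{ for all }k .
\]
\end{lemma}

\begin{proof}
Letting $k\to0$ gives $\|\phi_T\|_2\le\lT^C\epsilon\sigma(T)$. By \eqref{add}, for $t,r$ in a window,
\[
|\sigma(t+r)^2-\sigma(t)^2-\sigma(r)^2|\le\lT^C\epsilon^2\sigma(t)\sigma(r).
\]
Iterating with $r=t$ proves the first claim for $t=2^{-j}T$. Write a general $t\in\W_a$ as a sum of distinct times of this form in $\W_{a+1}$, plus a remainder $r\le2Te^{-\lT^{a+1}}$. By \eqref{rough}, $\sigma(r)=\ngl\sqrt t$. As $\sigma$ is subadditive, every partial sum has $\sigma\le C\sqrt{\nu t}$. Adding the $O(\lT^{a+1})$ pieces one at a time proves the first claim.

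Next, \eqref{mult} and $|x^i-y^i|\le i|x-y|$ for $x,y\in[-1,1]$ give
\[
|\Phi_k(T)-\Phi_k(t_0)^{2^n}|\le\sum_{j=1}^n2^{j-1}v_k(2^{-j}T)^2\le\lT^C\epsilon^2\nu|k|^2T .
\]
By Taylor's formula and \eqref{rough}, $|\Phi_k(t_0)-e^{-\nu(t_0)|k|^2t_0}|\le C|k|^4t_0^2\log^2T$. Multiplied by $2^n$, this is at most $(\epsilon^2\nu|k|^2T)^2$. We may assume $\epsilon^2\nu|k|^2T\le1$, since otherwise the second claim is trivial. It remains to replace $\nu(t_0)$ by $\nu$ using the first claim.
\end{proof}

In particular $\nu$ is slowly varying. Consequently
\begin{equation}\label{potter}
\nu(t)\le C(T/t)^{1/4}\nu(T)\quad\text{for }t\le T,\qquad\lambda^2\widetilde D(\lambda)\sim4\nu(1/\lambda)\quad\text{as }\lambda\to0 .
\end{equation}

\begin{lemma}\label{mom}
For every $a$, large $T$ and $2\le b\le\lT^a$, we have $\|X_T^*\|_b\le Cb\,\sigma(T)$.
\end{lemma}

\begin{proof}
Divide $[0,T]$ into $\lfloor e^{\lT^2}\rfloor$ equal intervals with endpoints $r_i$. Let $Y_i:=\E[|X_T-X_{r_i}|\,|\,\F_{r_i}]$, and let $Z$ be $\max_iY_i$ plus the largest oscillation of $X$ on one interval. Lemma \ref{jn} gives $\|X_T^*\|_b\le Cb\|Z\|_b$.

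The variable $Y_i$ has the law of $E^\omega|X_{T-r_i}|$, and its mean is at most $2\sigma(T)$. The oscillation is $\ngl\sqrt T$ by \eqref{rough}. So Proposition \ref{conc} gives, with $q=\lT^a$,
\[
\|Z\|_q\le2\sigma(T)+\lT^C\sqrt\theta\,\big(\|X_T^*\|_q+\sqrt T\big).
\]
Since $q\lT^C\sqrt\theta\to0$, the two inequalities imply $\|Z\|_q\le3\sigma(T)$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{qip}]
We first work on $[0,1]$ under $\P$. By Lemma \ref{clt}, the increments of $X^T$ converge in law to those of Brownian motion. Take bounded Lipschitz functions of the past and of the future increments at a time $t\in(0,1)$. Conditioning on $\eta_{tT}$ and using Proposition \ref{conc} shows that their covariance tends to zero. So the finite-dimensional distributions converge. Lemma \ref{mom}, \eqref{rough} and \eqref{potter} give $\E|X^T(t)-X^T(r)|^4\le C|t-r|^{3/2}$, hence tightness.

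If $G$ is bounded and Lipschitz on $C([0,1];\R^2)$, Proposition \ref{conc} and Lemma \ref{mom} give
\[
\Pb\big(|E^\omega G(X^T)-\E G(X^T)|>\lT^C\sqrt\theta\big)\le e^{-\lT^2}.
\]
This is summable along $T=2^i$. Applying Borel--Cantelli to a countable convergence-determining family of $G$, we get almost sure convergence along this sequence. Since $\nu$ is slowly varying, rescaling extends it to all $T$ and all compact time intervals.

The same argument applies to $G(X^T)=\min\{\sup_{[0,1]}|X^T|,\lT^3\}^4$, whose Lipschitz constant is a power of $\lT$. By Lemma \ref{mom}, $\E G(X^T)\le C$, and removing the truncation changes the expectation by at most $e^{-\lT^2}$. So, almost surely, $E^\omega\sup_{[0,1]}|X^T|^4$ is bounded along $T=2^i$, and therefore for all large $T$. This gives convergence of the second moments.

Finally, if $s<1$ or $\gamma>1$, then $\lT^C\theta$ is summable along $T=2^i$ by Corollary \ref{rate}. Lemma \ref{clt} then shows that $\log\nu(T)$ converges.
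\end{proof}

\section{Linearisation of the quenched mean}\label{s:lin}

In this section $s\in[1,\infty]$ or $\gamma\in(0,\frac12]$. We write
\[
\nu:=\nu(T),\qquad\delta:=1/\nu,\qquad R_t:=\sqrt{\nu t},\qquad R:=R_T,
\]
and $g_t$ is the kernel of $e^{\nu t\Delta}$. Note that $\int_0^TR_r^{-1}\ud r=2\delta R$ and $\int_{t_0}^TR_r^{-2}\ud r\le n\delta$. A random field is called \emph{stationary} if its value at $x$ is its value at $0$ in the environment shifted by $x$.

The function $\delta$ is a rate. Indeed, by \eqref{rough} and Lemma \ref{clt} we only need $\nu/\lT^j\to\infty$ for all $j$. For $s\ge1$ this follows from Corollary \ref{spread} and \eqref{potter}. For $\gamma\le\frac12$, \eqref{two} and \eqref{potter} give
\begin{equation}\label{numu}
\nu\ge c(\log T)^\gamma .
\end{equation}
By Lemma \ref{clt} the particle spreads at level $c\nu$, so Proposition \ref{heat} now gives
\begin{equation}\label{sharp}
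|\rho_T|_\infty\prec R^{-2},\qquad\Theta(T)\prec\delta .
\end{equation}
Section \ref{s:qip} thus applies with $\theta=\delta$. Since $\min\{2,x^2\}\le2x$, it shows that for $\epsilon=\delta^{1/2}$
\begin{equation}\label{Heps}
U_k(T)-e^{-|k|^2R^2}\prec\epsilon|k|R,\qquad\phi_T\prec\epsilon R .
\end{equation}
Whenever we use an estimate at a time $t$ in a window, Lemma \ref{clt} allows us to replace $\nu(t)$ by $\nu$.

\subsection{Improved concentration}

\begin{lemma}\label{tree}
Suppose that \eqref{Heps} holds with $\epsilon\in\{\delta^{1/2},\delta\}$. Let $f(x)=x_1$ or $f(x)=e^{\iota k\cdot x}/|k|$, and $\bar u_r:=e^{\nu(T-r)\Delta}f$. There is a random field $z$ such that, uniformly in $h$,
\[
\partial_hE^\omega f(X_T)=\int_{t_0}^T\!\int\rho_r\,h_r\cdot\nabla(\bar u_r+z_r)\ud r+\ngl\sqrt T,\qquad\int_0^T\!\int\rho_r|\nabla z_r|^2\ud r\prec\epsilon^2R^2 .
\]
If $f(x)=x_1$, then $z_r$ is stationary and $z_r(0)\prec\epsilon R$.
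\end{lemma}

\begin{proof}
Let $I=[r_I,t_I)$ range over the dyadic subintervals of $[0,T)$ of length at least $t_0$ which are the right half of their parent. Let $I^-$ be the left half of that parent. Let $r^+$ be the first multiple of $t_0$ larger than $r$. The intervals $I$ with $r\in I^-$ number at most $n$ and partition $[r^+,T)$. Telescoping gives $P_{r,T}f=\bar u_r+z_r+\zeta_r$, where
\[
z_r:=\sum_{I:\,r\in I^-}P_{r,r_I}e_I,\qquad e_I:=P_{r_I,t_I}\bar u_{t_I}-\bar u_{r_I},\qquad\zeta_r:=P_{r,r^+}\bar u_{r^+}-\bar u_r .
\]
By \eqref{Heps} in the environment $\eta_{r_I}$, we have $e_I(X_{r_I})\prec\epsilon R_{|I|}$. Hence \eqref{ito} gives
\[
\int_0^T\!\int\rho_r|\nabla z_r|^2\ud r\le n\sum_IE^\omega|e_I(X_{r_I})|^2\prec\epsilon^2\nu T .
\]
If $f$ is linear then $e_I$ is stationary, which gives the last assertion.

By \eqref{duh} and Lemma \ref{layer}, it remains to bound the contribution of $\zeta$. As $h$ is divergence-free,
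\[
\Big|\int_{t_0}^T\!\int\rho\,h\cdot\nabla\zeta\Big|^2=\Big|\int_{t_0}^T\!\int\zeta\,h\cdot\nabla\rho\Big|^2\le\int_{t_0}^T\!\int\rho|h|^2|\zeta|^2\ \cdot\int_{t_0}^T\!\int\frac{|\nabla\rho|^2}\rho .
\]
The last factor is the increase of the entropy $-\int\rho\log\rho$. By \eqref{nash} and the maximality of Gaussian entropy, it is at most $\log(CE^\omega|X_T|^2/t_0)\prec\log T$. For the first factor let $b:=\log T$, so that $T^{1/b}=e$. H\"older's inequality, \eqref{cm} and \eqref{nash} give
\[
\int\rho_r|h_r|^2|\zeta_r|^2\le C\big|\rho_r|\zeta_r|^2\big|_b\le\frac Cr\big(E^\omega|\zeta_r(X_r)|^{2b}\big)^{1/b}.
\]
Since $\bar u$ is $1$-Lipschitz in space, \eqref{rough} gives $\|\zeta_r(X_r)\|_{2b}\le Cb^{3/2}\sqrt{t_0}=\ngl\sqrt T$. This suffices because $q\le b$.
\end{proof}

\begin{proposition}\label{opt}
The estimates \eqref{Heps} and the conclusions of Lemma \ref{clt} hold with $\epsilon=\delta$.
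\end{proposition}

\begin{proof}
Apply Lemma \ref{tree} with $\epsilon=\delta^{1/2}$. By \eqref{cm} and \eqref{sharp},
\[
|\partial E^\omega f(X_T)|\le C\int_{t_0}^T|\rho_r|_2\ud r+\Big(\sum_{j<n}\Theta(2^jt_0)\Big)^{1/2}\Big(\int_0^T\!\int\rho|\nabla z|^2\Big)^{1/2}+\ngl\sqrt T\prec\delta R .
\]
So \eqref{poinc} gives $\phi_T\prec\delta R$ and $U_k(T)-\Phi_k(T)\prec\delta|k|R$. Lemma \ref{clt} with $\epsilon=\delta$ gives the rest.
\end{proof}

\subsection{A quenched local limit theorem}

\begin{proposition}\label{llt}
With $b:=\log T$, and uniformly in $y\in\R^2$,
\begin{enumerate}
\item[(i)] $|\rho_T-g_T|_1\prec\delta$;
\item[(ii)] $\rho_T(y)-g_T(y)\prec\delta R^{-2}$;
\item[(iii)] $|\rho_T-g_T|_b\prec\delta R^{-2}$ and $|\rho_T-g_T|_2\prec\delta R^{-1}$;
\item[(iv)] $|\Eb\rho_T-g_T|_2\le\lT^C\delta^2R^{-1}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) For probability densities $f_1,f_2$ and any ball $\mathcal B$,
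\begin{equation}\label{ball}
|f_1-f_2|_1\le2\int_{\mathcal B}|f_1-f_2|+2\int_{\mathcal B^c}f_1 .
\end{equation}
In this part we replace $t_0$ by $T/(2^n-1)$. We first smear the starting point. By translation invariance,
\[
\Eb\int|\nabla_x\rho_{0,r}(0,y)|^2\ud y=\Eb\int|\nabla_x\rho_{-r,0}(x,0)|^2\ud x .
\]
By \eqref{nash}, the right side is at most $C/T^2$ for some $r\in[T/2,T]$. For this $r$ we get $\Eb|\rho_r-P^*_{0,r}g_{t_0}|_2^2\le C\nu t_0/T^2$. Apply \eqref{ball} with radius $\sqrt T(T/t_0)^{1/6}$, then \eqref{rough}, then the $L^1$ contractivity of $P^*_{r,T}$. The result is $\Eb|\rho_T-P^*_{0,T}g_{t_0}|_1\le C(t_0/T)^{1/3}\log T$. This distance is bounded by $2$, so it is negligible.

Now let $t_j:=2^jt_0$, $r_j:=t_j-t_0$ and $w_j:=P^*_{r_j,r_{j+1}}g_{t_j}-g_{t_{j+1}}$. Telescoping gives $|P^*_{0,T}g_{t_0}-g_{T+t_0}|_1\le\sum_{j<n}|w_j|_1$. Write $\check U_k$ for $U_k(t_j)$ in the reversed environment centred at $(r_{j+1},y)$. By Proposition \ref{opt},
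\[
w_j(y)=\int e^{\iota k\cdot y-\nu|k|^2t_j}\big(\check U_k-e^{-\nu|k|^2t_j}\big)\frac{\mathrm dk}{(2\pi)^2}\prec\delta R_{t_j}^{-2}.
\]
So $|w_j|_1\prec\delta$, by \eqref{ball} with $f_1=g_{t_{j+1}}$ and radius $\lT R_{t_j}$. Since $|g_{T+t_0}-g_T|_1=\ngl$, (i) follows.

(ii) We have
\[
\rho_T(y)-g_T(y)=\int(\rho_{T/2}-g_{T/2})(x)\,\rho_{T/2,T}(x,y)\ud x+\int g_{T/2}(x)\big(\rho_{T/2,T}(x,y)-g_{T/2}(y-x)\big)\ud x ,
\]
and $\rho_{T/2,T}(y+\cdot,y)$ has the law of $\rho_{T/2}$. Apply (i) and \eqref{sharp}.

(iii) Let $t':=Te^{-\lT^2}$, $T':=T-t'$ and $w:=\rho_{T'}-g_{T'}$. By Lemma \ref{mom} there is a ball $\mathcal B$ of radius $\lT^CR$ outside which $\Eb\rho_{T'}+g_{T'}$ has mass at most $e^{-q\lT^2}$. Using (ii) inside and \eqref{nash} outside,
\[
\Eb|w|_q^q\le|\mathcal B|(\lT^C\delta R^{-2})^q+(C/T)^{q-1}e^{-q\lT^2}.
\]
By \eqref{nash}, $|P^*_{T',T}w|_\infty\le(C/t')^{1/q}|w|_q$, and $(R^2/t')^{1/q}\le C$. Hence $|P^*_{T',T}w|_\infty\prec\delta R^{-2}$. The same holds for the $L^b$ norm, because the $L^1$ norm is at most $2$ and $T^{1/b}=e$. Next, time reversal and Jensen's inequality give
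\[
\Eb|P^*_{T',T}g_{T'}-g_{T'}|_b^b\le\E|X_{t'}|^b\,|\nabla g_{T'}|_b^b .
\]
By \eqref{rough}, $|P^*_{T',T}g_{T'}-g_T|_b=\ngl R^{-2}$. Adding the two estimates proves the first bound. The second follows by interpolation with (i).

(iv) We use Plancherel's theorem. For $|k|\le\lT/R$, Proposition \ref{opt} gives $|\Phi_k(T)-e^{-|k|^2R^2}|\le\lT^C\delta^2$. For larger $k$, \eqref{mult} gives $|\Phi_k(T)|\le2e^{-|k|^2R^2}+2d_k$, where $d_k:=\Eb|U_k(T/2)-e^{-|k|^2R^2/2}|^2$. By (i) and (iii), $\sup_kd_k\le\lT^C\delta^2$ and $\int d_k\ud k\le\lT^C\delta^2R^{-2}$. So $\int d_k^2\ud k\le\lT^C\delta^4R^{-2}$.
\end{proof}

\subsection{The linear term}

Let $\phi_{r,t}(x):=\int\rho_{r,t}(x,y)(y-x)\ud y$. This field is stationary, and $\phi_{0,t}(0)=\phi_t$. We need the following form of large-scale regularity.

\begin{lemma}\label{reg}
For $r\in[0,T]$ we have $\phi_{r,T}=\mathsf G_r+\mathsf H_r$, with stationary fields satisfying $\nabla\mathsf G_r\prec\delta$ and $\mathsf H_r\prec\delta^3R$.
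\end{lemma}

\begin{proof}
For $t$ in a window let $\mathcal R_t:=P_{0,t}-e^{\nu t\Delta}$. If $F$ is stationary and $F\prec A$, then
\begin{equation}\label{onestep}
\nabla e^{\nu t\Delta}F\prec A/R_t,\qquad\mathcal R_tF\prec\delta A,\qquad\mathcal R_tF\prec\delta R_tA'+\ngl A\quad\text{if also }\nabla F\prec A'.
\end{equation}
The first bound is Minkowski's inequality. For the others, write $\mathcal R_tF(0)=\int(\rho_t-g_t)(y)(F(y)-F(0))\ud y$. On a ball of radius $\lT^CR_t$, use Proposition \ref{llt}(ii) with $F(y)-F(0)\prec A$ or $F(y)-F(0)\prec|y|A'$. Outside it, Cauchy--Schwarz, the invariance of $\Pb$ and Lemma \ref{mom} give $\ngl A$.

By stationarity in time it suffices to decompose $\phi_{0,t}$ for $t\le T$. We have $\phi_{0,t}=\sum_{j\ge1}P_{0,t_j}\phi_{t_j,2t_j}+\ngl\sqrt T$, where the sum runs over $t_j=2^{-j}t\ge t_0$. Fix $j$ and let $t':=\delta^2t_j$, so that $R_{t'}=\delta R_{t_j}$. Proposition \ref{opt} gives $\phi_{t_j,2t_j}\prec\delta R_{t_j}$. By \eqref{onestep},
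\[
P_{t',t_j}\phi_{t_j,2t_j}=F'+F'',\qquad F'\prec\delta R_{t_j},\quad\nabla F'\prec\delta,\quad F''\prec\delta^2R_{t_j}.
\]
Now apply $P_{0,t'}=e^{\nu t'\Delta}+\mathcal R_{t'}$ and use \eqref{onestep} again:
\[
\nabla e^{\nu t'\Delta}(F'+F'')\prec\delta,\qquad\mathcal R_{t'}(F'+F'')\prec\delta^3R_{t_j}.
\]
Summing over the at most $n$ values of $j$ completes the proof.
\end{proof}

\begin{proposition}\label{lin}
Let $\psi:=\int_0^T\!\int g_r\,\omega_r\ud r$ and $\chi:=\phi_T-\psi$. Then $\|\chi\|_2\le\lT^C\delta^2R$, and the projection of $\chi$ on the first chaos has norm at most $\lT^C\delta^3R$.
\end{proposition}

\begin{proof}
We treat the first coordinate and drop its index. All time integrals below are over $[t_0,T]$. The rest of the integral defining $\psi$ changes $\partial_h\psi$ by $O(\sqrt{t_0})$. By Lemma \ref{tree} with $\epsilon=\delta$,
\[
\partial_h\chi=\iint(\rho-g)h^1+\iint\rho\,h\cdot\nabla z+\ngl\sqrt T .
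\]
The first term is $\prec\delta^2R$, uniformly in $h$, by Proposition \ref{llt}(iii). By the $L^b$ bound there and \eqref{cm}, we also have $\sup_h\iint|\rho-g||h|^2\le\lT^C\delta^2$ outside an event of probability $e^{-\lT^2}$. That event contributes $\ngl R$ to the $L^2$ norm of the second term, which is $\prec R$. Outside it we split $\rho=(\rho-g)+g$ and integrate by parts in the second piece:
\[
\Big|\iint\rho\,h\cdot\nabla z\Big|\le\lT^C\delta\Big(\iint(\rho+g)|\nabla z|^2\Big)^{1/2}+C\int|z_r\nabla g_r|_2\ud r .
\]
As $z$ is stationary, $\Eb\iint g|\nabla z|^2=\Eb\iint\rho|\nabla z|^2\le\lT^C\delta^2R^2$. Also $\big\||z_r\nabla g_r|_2\big\|_2\le\lT^C\delta R\,R_r^{-2}$. So the right side has $L^2$ norm at most $\lT^C\delta^2R$, and \eqref{poinc} gives the first claim.

For the second claim, use \eqref{duh} and Lemmas \ref{layer} and \ref{reg}. Since $\Eb\nabla\mathsf G_r=0$,
\[
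\Eb\,\partial_h\chi=\iint(\Eb\rho-g)h^1+\iint h\cdot\Eb[(\rho-g)\nabla\mathsf G]-\iint h\cdot\Eb[\mathsf H\nabla\rho]+\ngl\sqrt T .
\]
Apply Cauchy--Schwarz in $\omega$ at each point, and then in space. By \eqref{cm}, Proposition \ref{llt} and Lemma \ref{reg}, the first two terms are at most $\lT^C\delta^2\int R_r^{-1}\ud r\le\lT^C\delta^3R$. The third is at most $\lT^C\delta^3R\int(\Eb|\nabla\rho_r|_2^2)^{1/2}\ud r$. By \eqref{nash}, each dyadic interval contributes at most $C$ to this integral.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{logs}}\label{s:end}

We stay in the setting of Section \ref{s:lin}. The variable $\psi$ lies in the first chaos and $\|\psi\|_2\le\lT^C\delta R$. The map $\omega\mapsto\check\omega$ preserves $\Pb$ and each chaos. So \eqref{add} and Proposition \ref{lin} give
\begin{equation}\label{step}
4T\big(\nu(2T)-\nu(T)\big)=-\Eb[\phi_T(\check\omega)\cdot\phi_T(\omega)]=\mathcal I+O(\lT^C\delta^4R^2),
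\end{equation}
where, by \eqref{cov},
\[
\mathcal I:=-\Eb[\psi(\check\omega)\cdot\psi(\omega)]=\int\Big(\frac{1-e^{-T(\nu|p|^2+m(p))}}{\nu|p|^2+m(p)}\Big)^2\varpi(\mathrm dp).
\]
The momenta with $T|p|^2\notin[e^{-\lT^2},e^{\lT^2}]$ contribute $\ngl T$ to $\mathcal I$. For the others, $\hat V(p)=1+\ngl$. For these we also have $m(p)/|p|^2=\mu+\ngl$ with $\mu:=\mathbf 1_{\{s=1\}}$ if $s\ge1$, and $m(p)/|p|^2\sim\mu:=(\log T)^\gamma$ for \eqref{mg}. Finally, $\int_0^\infty(1-e^{-x})^2x^{-2}\ud x=2\log2$ gives
\begin{equation}\label{int}
\int\Big(\frac{1-e^{-T(\nu+\mu)|p|^2}}{(\nu+\mu)|p|^2}\Big)^2\frac{\mathrm dp}{(2\pi)^2}=\frac{T\log2}{2\pi(\nu+\mu)} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{main}]
By \eqref{step}, \eqref{int} and $\delta^4R^2=T\nu^{-3}$,
\[
\nu(2T)-\nu(T)=\frac{\log2}{8\pi(\nu+\mu)}+O\Big(\frac{\lT^C}{\nu^3}\Big).
\]
So $y(T):=(\nu(T)+\mu)^2$ satisfies $y(2T)-y(T)=\frac{\log2}{4\pi}+O(\lT^C/y(T))$. The error tends to zero because $\delta$ is a rate, whence $y(T)\sim\frac1{4\pi}\log T$. We insert this in the error and sum over the times $2^{-i}T$, down to a fixed large time. This gives
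\[
y(T)=\frac{\log T}{4\pi}+O(\lT^{C+1}).
\]
Take the square root and recall that $D=4\nu$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{logs}]
Let $\gamma\le\frac12$. Then $\mu\le C\nu$ by \eqref{numu}, so \eqref{step} and \eqref{int} give
\[
\nu(2T)^2-\nu(T)^2=(1+o(1))\,\frac{\log2}{4\pi}\,\frac\nu{\nu+\mu}.
\]
The last ratio lies in $[c,1]$, so $\nu\asymp\sqrt{\log T}$. If $\gamma<\frac12$, the ratio therefore tends to $1$ and $\nu^2\sim\frac1{4\pi}\log T$.

If $\gamma=\frac12$, the sequence $x_i:=\nu(2^i)^2/(i\log2)$ stays in a compact subset of $(0,\infty)$, and
\[
x_{i+1}-x_i=\frac{\Psi(x_i)+o(1)}{i+1},\qquad\Psi(x):=\frac{\sqrt x}{4\pi(\sqrt x+1)}-x .
\]
The function $\Psi$ is positive on $(0,x_*)$ and negative on $(x_*,\infty)$, where $\sqrt{x_*}=\frac12(\sqrt{1+1/\pi}-1)$. The steps tend to zero and $\sum1/i$ diverges, so $x_i\to x_*$. Slow variation extends this limit to all $T$.

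Finally let $\gamma\in(\frac12,1]$. Then $|p|^2J(p)=o(m(p))$ as $p\to0$, so both sides of \eqref{two} are asymptotic to $\frac1{2\pi}\int_1^{|\log\lambda|}x^{-\gamma}\ud x$. By \eqref{potter}, so is $D(1/\lambda)$.
\end{proof}

\appendix
\section{Technical lemmas}\label{s:app}

The first lemma is the forward-backward martingale estimate, also known as the It\^o trick \cite{KLO,GJ}.

\begin{lemma}\label{roughlem}
For $t>0$ and $q\ge2$, $\|X_t^*\|_q\le Cq\sqrt{t\log(2+t)}$.
\end{lemma}

\begin{proof}
Let $\lambda:=1/t$ and $f_r:=(\lambda+m(-\iota\nabla)-\Delta)^{-1}\omega_r$. This field is Gaussian, with
\[
\|f_r(0)\|_q\le C\sqrt{qt},\qquad\|\nabla f_r(0)\|_q\le C\sqrt{q\log(2+t)} .
\]
By invariance of $\Pb$, the same bounds hold at $X_r$. In the natural filtration of $(\omega_r,B_r)$, It\^o's formula gives
\[
\mathrm df_r(X_r)=(\lambda f_r-\omega_r+\omega_r\cdot\nabla f_r)(X_r)\ud r+\mathrm d\mathsf M_r,\qquad\mathrm d\lb\mathsf M\rb_r\le\big(2|\nabla f_r(X_r)|^2+C\log(2+t)\big)\ud r .
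\]
The process reversed at time $t$ satisfies the same identity, with a martingale $\check{\mathsf M}$ and the opposite sign in front of $\omega\cdot\nabla f$. Adding the two identities,
\[
\int_0^r\omega_{r'}(X_{r'})\ud r'=\lambda\int_0^rf_{r'}(X_{r'})\ud r'+\tfrac12\big(\mathsf M_r+\check{\mathsf M}_t-\check{\mathsf M}_{t-r}\big).
\]
We conclude by the Burkholder--Davis--Gundy inequality, whose constant is $C\sqrt q$ for continuous martingales.
\end{proof}

The second lemma combines two known inequalities. See \cite{HT} for general results of this type.

\begin{lemma}\label{matrix}
Let $\mathsf A$ be a bounded, Malliavin differentiable, real $N\times N$ matrix. Suppose that almost surely $\sum_\alpha|\partial(\mathsf Af)_\alpha|^2\le v$ and $\sum_\alpha|\partial(\mathsf A^*f)_\alpha|^2\le v$ for all unit vectors $f$. Then, for $\beta>0$,
\[
\Eb\exp\big(\beta\|\mathsf A-\Eb\mathsf A\|_{\rm op}\big)\le2Ne^{\pi^2\beta^2v/8}.
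\]
\end{lemma}

\begin{proof}
Let $(h_i)$ be an orthonormal basis of the Cameron--Martin space. Conditioning on finitely many coordinates preserves the hypotheses, so we may assume the basis finite. The symmetric matrix $\mathsf S:=\big(\begin{smallmatrix}0&\mathsf A\\\mathsf A^*&0\end{smallmatrix}\big)$ satisfies $\sum_i(\partial_{h_i}\mathsf S)^2\le v$, and the top eigenvalue of $\mathsf S-\Eb\mathsf S$ is $\|\mathsf A-\Eb\mathsf A\|_{\rm op}$. Let $\xi_i$ be independent standard Gaussians, independent of $\omega$. For convex $\Psi$, the Maurey--Pisier inequality \cite[Theorem 2.2]{Pi} states that
\[
\Eb\Psi(\mathsf S-\Eb\mathsf S)\le\Eb\Psi\Big(\frac\pi2\sum_i\xi_i\,\partial_{h_i}\mathsf S\Big).
\]
Take $\Psi=\operatorname{tr}\exp(\beta\,\cdot)$. Given $\omega$, apply the bound $\E\operatorname{tr}\exp(\sum\xi_i\mathsf B_i)\le\operatorname{tr}\exp(\frac12\sum\mathsf B_i^2)$ for fixed symmetric matrices $\mathsf B_i$ \cite[Sections 3--4]{Tr}.
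\end{proof}

The last lemma is a John--Nirenberg inequality in the style of Garsia \cite{Ga}.

\begin{lemma}\label{jn}
Let $(x_i)_{0\le i\le N}$ be adapted to $(\mathcal G_i)$ and in $L^b$, where $b\ge2$ and $x_0=0$. Suppose that $|x_i-x_{i-1}|\le Z$ and $\E[|x_N-x_i|\,|\,\mathcal G_i]\le Z$ for all $i$. Then $x^*:=\max_i|x_i|$ satisfies $\|x^*\|_b\le Cb\|Z\|_b$.
\end{lemma}

\begin{proof}
For $u,u'>0$, let $\tau$ and $\tau'$ be the first indices at which $|x_i|$ exceeds $u$ and $u+u'$, respectively. On $\{\tau'\le N\}$ we have $u'\le|x_\tau-x_{\tau-1}|+|x_N-x_\tau|+|x_N-x_{\tau'}|$. Conditioning at $\tau$ and at $\tau'$ gives
\[
u'\,\P(x^*>u+u')\le3\E[Z;\,x^*>u].
\]
Take $u'=u/b$, multiply by $u^{b-2}$ and integrate in $u$. This gives $\E(x^*)^b\le Cb\,\E[Z(x^*)^{b-1}]$, and H\"older's inequality concludes.
\end{proof}

\end{document}
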